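\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=black]{hyperref}
\usepackage[toc,page]{appendix}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}

\title{Boundary blow-up for fully nonlinear Hessian equations: radial symmetry for arbitrary nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $C^2$ solution to
\begin{align}\label{star}\tag{$*$}
\begin{cases}
f(\lambda(\nabla^2u))=g(u),\quad \lambda(\nabla^2u)\in\Gamma & \text{in }B\\
u=+\infty & \text{on }\partial B
\end{cases}
\end{align}
in a ball $B\subset\R^n$ is radially symmetric. Here $(f,\Gamma)$ is any concave, homogeneous, elliptic pair of Caffarelli--Nirenberg--Spruck type, such as a $k$-Hessian operator or a Hessian quotient, and $g$ is any locally Lipschitz function. No monotonicity, convexity or growth condition is placed on $g$. This establishes for Hessian equations the symmetry that Brezis conjectured for semilinear equations.\medskip

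We also treat uniformly elliptic operators which need not be concave, provided that $g\geq0$ near infinity, and symmetric domains other than balls. The proof does not estimate $\nabla u$ in a whole neighbourhood of the boundary. We select a sequence of level sets by a maximal function argument, and control the direction of $\nabla u$ on these level sets alone by a two-point maximum principle. This is enough to start the method of moving planes.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By the theorem of Gidas, Ni \& Nirenberg \cite{GNN79}, a solution to $\Delta u=g(u)$ in a ball is radially symmetric if it is constant on the boundary and smaller than that constant inside. One only needs $g$ to be Lipschitz, and the theorem extends to rotationally invariant fully nonlinear equations \cite{Li91,BN91,DS07}. Much less is known when the boundary value is $+\infty$. Such solutions, called \textit{large solutions}, go back to Keller \cite{K57} and Osserman \cite{O57}, and they describe complete metrics in conformal and affine geometry \cite{LN74,CY82}. A conjecture of Brezis, recorded by Porretta \& V\'eron \cite{PV06}, asserts that every large solution to $\Delta u=g(u)$ in a ball is radially symmetric, for any locally Lipschitz $g$.\medskip

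In this paper we study the same question for fully nonlinear equations, and we answer it completely for concave Hessian equations. Let $\Omega\subset\R^n$ ($n\geq2$) be a bounded domain and let $F(M)=f(\lambda(M))$, where $\lambda(M)$ denotes the eigenvalues of the symmetric matrix $M$. We write $M\in\Gamma$ to mean $\lambda(M)\in\Gamma$, and consider solutions $u\in C^2(\Omega)$ to
\begin{align}\label{eq}
\begin{cases}
F(\nabla^2u)=g(u),\quad \nabla^2u\in\Gamma & \text{in }\Omega\\
u(x)\rightarrow+\infty & \text{as }\operatorname{dist}(x,\partial\Omega)\rightarrow0.
\end{cases}
\end{align}
Throughout, $g$ is locally Lipschitz on the range $[\min u,\infty)$ of $u$. Our main class of operators is that of Caffarelli, Nirenberg \& Spruck \cite{CNS85}:
\begin{align}
&\Gamma\subset\R^n\text{ is an open convex symmetric cone with }\Gamma_n^+\subseteq\Gamma\subseteq\Gamma_1^+,\label{A1}\\
&f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)\text{ is symmetric, concave and homogeneous of degree one},\label{A2}\\
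&f>0\text{ and }\partial_{\lambda_i}f>0\text{ in }\Gamma,\qquad f=0\text{ on }\partial\Gamma.\label{A3}
\end{align}
Here $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$, where $\sigma_k$ is the $k$'th elementary symmetric polynomial. Examples are $f=\sigma_k^{1/k}$ and $f=(\sigma_k/\sigma_l)^{1/(k-l)}$ on $\Gamma_k^+$, for $1\leq l<k\leq n$. In general these operators are not uniformly elliptic. Our first main result is:

\begin{thm}\label{TA}
Suppose that $(f,\Gamma)$ satisfies \eqref{A1}--\eqref{A3} and that $\Omega$ is a ball centred at the origin. Then every solution to \eqref{eq} is radially symmetric, and $\partial_ru>0$ away from the origin.
\end{thm}

Nothing is assumed on $g$ beyond local Lipschitz continuity. For instance, $g(t)=e^t(2+\sin e^{t^2})$ is allowed. We do not assume a Keller--Osserman condition either, since the one we need follows from the existence of $u$.\medskip

Our second result concerns uniformly elliptic operators, which need not be concave or differentiable. In this case we set $\Gamma=\R^n$ and assume, for some $\Lambda\geq1$, that
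\begin{align}
&F(O^tMO)=F(M)\text{ and }F(sM)=sF(M)\quad\text{for }O\in O(n),\ s>0,\label{B1}\\
&\Lambda^{-1}\operatorname{tr}Z\leq F(M+Z)-F(M)\leq\Lambda\operatorname{tr}Z\quad\text{for }Z\geq0.\label{B2}
\end{align}
The Laplacian, the Pucci operators and rotationally invariant homogeneous Isaacs operators are of this type.

\begin{thm}\label{TB}
Suppose that $F$ satisfies \eqref{B1}--\eqref{B2} and that $g(t)\geq0$ for all large $t$. Then the conclusion of Theorem \ref{TA} holds.
\end{thm}

\begin{rmk}
In Theorem \ref{TA} the positivity of $g$ is forced by the condition $\nabla^2u\in\Gamma$. In Theorem \ref{TB} the sign of $g$ is a real hypothesis. For the Laplacian we therefore obtain the conjecture of Brezis when $g\geq0$ near infinity. We do not treat functions $g$ which are negative at arbitrarily large values.
\end{rmk}

Our last result concerns other domains. Write $x=(x_1,x')$ and let $\nu$ be the outward unit normal to $\partial\Omega$. We assume that $\Omega$ is symmetric about $\{x_1=0\}$ and that
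\begin{align}\label{dom}
\nu_1>0\text{ on }\partial\Omega\cap\{x_1>0\},\qquad (s,x')\in\Omega\text{ whenever }x\in\overline\Omega\text{ and }|s|<|x_1|.
\end{align}
Any symmetric strictly convex $C^1$ domain satisfies \eqref{dom}. We call $\Omega$ \textit{strictly $(k-1)$-convex} if the principal curvatures $\kappa$ of $\partial\Omega$ satisfy $\sigma_l(\kappa)>0$ for $1\leq l\leq k-1$.

\begin{thm}\label{TC}
Let $\Omega$ be symmetric about $\{x_1=0\}$ and satisfy \eqref{dom}. Suppose that either:
\begin{enumerate}
\item $\Omega$ is $C^2$, and $F$ and $g$ are as in Theorem \ref{TB}, or
\item $\Omega$ is smooth and strictly $(k-1)$-convex, and $(f,\Gamma)=(\sigma_k^{1/k},\Gamma_k^+)$ with $2\leq k\leq n$.
\end{enumerate}
Then every solution to \eqref{eq} is even in $x_1$, and $\partial_1u>0$ in $\Omega\cap\{x_1>0\}$.
\end{thm}

We now compare these results with earlier work. For the Laplacian in a ball, Porretta \& V\'eron \cite{PV06} proved symmetry when $g$ is convex at infinity and satisfies the Keller--Osserman condition. Costin \& Dupaigne \cite{CD10} treated nonlinearities which are nondecreasing up to a linear term. Cort\'azar, Elgueta \& Garc\'ia-Meli\'an \cite{CEG19} generalised these results for $g$ positive near infinity, again under an additional asymptotic hypothesis on $g$. See also Kim \cite{Kim26} for recent work on gradient asymptotics and uniqueness. Large solutions to Monge--Amp\`ere and $k$-Hessian equations have been studied in \cite{CY82,Sal98,CSF00,GJ04,J06}, among others, and the uniformly elliptic case in \cite{AQ13}. These works concern existence, blow-up rates, convexity and uniqueness. As far as we are aware, symmetry in the fully nonlinear case was available only through uniqueness theorems, which require $g$ to be monotone.\medskip

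The difficulty in applying the method of moving planes to \eqref{eq} lies in the corner where a plane meets $\partial\Omega$. There, both $u$ and its reflection are infinite. Porretta \& V\'eron observed that one can cut off the corner once the direction of $\nabla u$ is known near $\partial\Omega$. A standard way to find this direction is to trap $u$ between two barriers and then apply interior regularity at small scales. For conformally invariant equations this was done by Li, Nguyen \& Xiong \cite{LNX23} and by Duncan \& Nguyen \cite{DN25}, using the small perturbation theorem of Savin \cite{Sav07}; in \cite{DN25} the resulting estimate starts a reflection argument. We follow the same order of steps, but meet three obstacles:
\begin{enumerate}
\item Since $g$ is not monotone, there is no comparison principle between solutions.
\item We have no control of $g'$, and $g$ may concentrate on very short intervals. So the rescaled equations have no uniform regularity, and neither Schauder theory nor \cite{Sav07} applies.
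\item The ellipticity of $F$ may degenerate as $x\rightarrow\partial\Omega$.
\end{enumerate}
For the first, we write our barriers as functions of the level $t=u(x)$, so that $g$ is only ever evaluated at one level. For the second, we note that the moving planes need only a \textit{sequence} of good level sets. We choose levels at which a Hardy--Littlewood maximal function is small. Near such a level, the effect of $g$ is removed by composing $u$ with a concave function that differs from the identity only at second order. This error is of the same size as the localising term in the method of Ishii \& Lions \cite{IL90}, which then gives a gradient estimate at points of the chosen level set. That method needs ellipticity in only one direction, in which the Hessian is negative, and this deals with the third obstacle.\medskip

In Section \ref{s2} we prove $C^0$ bounds near $\partial\Omega$ and construct the good level sets. In Section \ref{s3} we apply the method of moving planes and prove Theorems \ref{TA}, \ref{TB} and \ref{TC}. Appendix \ref{app} contains the proof of an elementary lemma on cones.

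\section{$C^0$ bounds and level sets near $\partial\Omega$}\label{s2}

In this section no symmetry of $\Omega$ is used, except in the first of the following three settings:
\begin{itemize}
\item[(S1)] $\Omega$ is the unit ball and $(f,\Gamma)$ satisfies \eqref{A1}--\eqref{A3}.
\item[(S2)] $\Omega$ is $C^2$, $F$ satisfies \eqref{B1}--\eqref{B2}, and $g\geq0$ near infinity.
\item[(S3)] $\Omega$ is smooth and strictly $(k-1)$-convex, and $(f,\Gamma)=(\sigma_k^{1/k},\Gamma_k^+)$ with $2\leq k\leq n$.
\end{itemize}
For $x$ near $\partial\Omega$, let $\bar x$ be the nearest point of $\partial\Omega$. We prove:

\begin{prop}\label{P}
Let $u$ solve \eqref{eq} in one of the settings (S1)--(S3). Then there exist $t_j\rightarrow\infty$ such that $\nabla u\neq0$ on $\{u=t_j\}$ and
\begin{align*}
\sup_{u(x)=t_j}\bigg|\frac{\nabla u(x)}{|\nabla u(x)|}-\nu(\bar x)\bigg|\rightarrow0\quad\text{as }j\rightarrow\infty.
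\end{align*}
\end{prop}

In Section \ref{s21} we choose a defining function for $\Omega$ which is adapted to $F$. In Section \ref{s22} we construct a one-dimensional blow-up profile, and in Section \ref{s23} we show that $u$ is close to it. Section \ref{s24} contains the gradient estimate at a point. The levels $t_j$ are chosen in Section \ref{s25}.\medskip

After adding a constant to $u$, we may assume that $\min u\leq0$ and $g\geq0$ on $[0,\infty)$. We use the following standard facts under \eqref{A1}--\eqref{A3} (see \cite{CNS85}). The matrices in $\Gamma$ form a convex cone, on which $F$ is concave and continuously differentiable with positive definite derivative. If $M\in\Gamma$ and $Z\geq0$, then $M+Z\in\Gamma$. By concavity and homogeneity,
\begin{align}\label{super}
F(M+Z)\geq F(M)+F(Z)\quad\text{for }M,Z\in\Gamma.
\end{align}

\subsection{Defining functions}\label{s21}

By a \textit{collar} we mean a compact neighbourhood $\NN$ of $\partial\Omega$ in $\overline\Omega$, together with a function $d\in C^2(\NN)$, such that $0\leq d\leq s_0$, $\nabla d\neq0$, $\{d=0\}=\partial\Omega$ and $\partial\NN=\partial\Omega\cup\{d=s_0\}$. For $x\in\NN$ and $a\in\R$ we set
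\begin{align*}
M(x,a)=a\,\nabla d\otimes\nabla d-\nabla^2d .
\end{align*}

\begin{lem}\label{L1}
In each of the settings (S1)--(S3) there exist a collar on which $u>0$, a nonincreasing Lipschitz function $\vartheta:(-\infty,s_0]\rightarrow[\frac12,1]$, an increasing locally Lipschitz bijection $H:[0,p_*)\rightarrow[0,\infty)$ with $0<p_*\leq\infty$, and a constant $K>0$, with the following properties. For $x\in\NN$, $a\in\R$, $p\in[0,p_*)$ and $|e|=1$:
\begin{enumerate}
\item If $\vartheta(d(x))a\geq H(p)+K$, then $M(x,a)\in\Gamma$ and $F(M(x,a))>p$.
\item If $\vartheta(d(x))a\leq H(p)-K$ and $M(x,a)\in\Gamma$, then $F(M(x,a))<p$.
\item $p\leq F(I+H(p)\,e\otimes e)$.
\end{enumerate}
\end{lem}

\begin{proof}
In each case $u>0$ on the collar once $s_0$ is small enough.\medskip

\noindent\textbf{Case (S1).} Take $d=\frac12(1-|x|^2)$, $s_0\leq\frac14$ and $\vartheta(s)=1-2\max\{s,0\}$, so that $\vartheta(d)=|x|^2$. Then $M(x,a)$ has eigenvalues $(1+\vartheta(d)a,1,\dots,1)$. Let $\mu\geq0$ be such that $(-\mu,1,\dots,1)\in\partial\Gamma$. The function $\varphi(s)=f(s-\mu,1,\dots,1)$ is concave and strictly increasing on $[0,\infty)$, with $\varphi(0)=0$. Let $p_*=\sup\varphi$ and $H=\varphi^{-1}$. Then $H$ is convex and increasing, hence locally Lipschitz. We have $M(x,a)\in\Gamma$ exactly when $1+\mu+\vartheta(d)a>0$, and in that case $F(M(x,a))=\varphi(1+\mu+\vartheta(d)a)$. The three properties follow with $K=\mu+2$.\medskip

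\noindent\textbf{Case (S2).} Take $d=\operatorname{dist}(\cdot,\partial\Omega)$, $\vartheta=1$ and $H(p)=p/F(e\otimes e)$. By \eqref{B1}, $F(H(p)\nabla d\otimes\nabla d)=p$. Since $\nabla^2d$ is bounded, the three properties follow from \eqref{B2} for $K$ large.\medskip

\noindent\textbf{Case (S3).} A smooth closed hypersurface can be evolved smoothly for a short time with inward normal speed $S(\kappa)$, provided that $S$ is smooth and symmetric with $\partial S/\partial\kappa_i>0$ at its principal curvatures \cite[Theorem 3.1]{HP99}. We apply this to $\partial\Omega$ with $S=\sigma_{k-1}^{1/(k+1)}$. As $S>0$, the evolving hypersurfaces foliate a collar for a short time, and they remain strictly $(k-1)$-convex. Let $d$ be the arrival time. If $\kappa$ denotes the principal curvatures of the level sets of $d$, then $|\nabla d|^{k+1}\sigma_{k-1}(\kappa)=1$. The restriction of $-\nabla^2d$ to a level set has eigenvalues $|\nabla d|\kappa$, and so
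\begin{align*}
\sigma_l(M(x,a))=a|\nabla d|^{l+1}\sigma_{l-1}(\kappa)+\sigma_l(-\nabla^2d)\quad\text{for }1\leq l\leq k.
\end{align*}
Thus $M(x,a)\in\Gamma_k^+$ for large $a$, and $\sigma_k(M(x,a))-a$ is bounded independently of $x$ and $a$. The three properties follow with $\vartheta=1$, $H(p)=p^k$ and $K$ large.
\end{proof}

The next lemma takes the place of a comparison principle.

\begin{lem}\label{L2}
Let $x$ be an interior point of $\NN$, let $t=u(x)$ and let $p\in[0,p_*)$. Let $q>0$ be $C^1$ near $t$, and let $\Psi'=-1/q$.
\begin{enumerate}
\item If $g(t)\leq p\,q(t)$ and $\vartheta(d(x))q'(t)\geq H(p)+K$, then $x$ is not a local maximum point of $\Psi(u)-d$.
\item If $g(t)\geq p\,q(t)$ and $\vartheta(d(x))q'(t)\leq H(p)-K$, then $x$ is not a local minimum point of $\Psi(u)-d$.
\end{enumerate}
\end{lem}

\begin{proof}
At a critical point of $\Psi(u)-d$ we have $\nabla u=-q\nabla d$, and hence
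\begin{align*}
\nabla^2(\Psi(u)-d)=M(x,q')-q^{-1}\nabla^2u.
\end{align*}
At a local maximum, $\nabla^2u\geq qM(x,q')$. Lemma \ref{L1} then gives $g(t)\geq qF(M(x,q'))>pq$, a contradiction. At a local minimum, $\nabla^2u\leq qM(x,q')$. Then $M(x,q')\in\Gamma$ and $g(t)\leq qF(M(x,q'))<pq$, which is again a contradiction.
\end{proof}

\subsection{The blow-up profile}\label{s22}

The function $P$ below plays the role of the slope of $u$ at the level $t$.

\begin{lem}\label{L3}
There exists a positive nondecreasing function $P\in C^1([0,\infty))$ such that $g/P<p_*$, $t/P(t)\rightarrow0$ as $t\rightarrow\infty$, and
\begin{align}\label{prof}
\psi(t):=\int_t^\infty\frac{ds}{P(s)}\leq s_0,\qquad \vartheta(\psi)\,P'=H\Big(\frac gP\Big)\quad\text{on }[0,\infty).
\end{align}
\end{lem}

\begin{proof}
\noindent\textbf{Step 1:} For $A>0$ with $g(0)/A<p_*$, let $P_A$ solve $P_A'=H(g/P_A)$ with $P_A(0)=A$. We show that $P_A$ exists on $[0,\infty)$. Suppose that its maximal interval is $[0,T)$ with $T<\infty$. The function $P_A$ is nondecreasing. It is bounded, because $P_A'$ is bounded on $[0,T)$ wherever $P_A$ is large. Hence $p_*<\infty$ and $g/P_A\rightarrow p_*$ as $t\rightarrow T$, so that $P_A'\rightarrow\infty$. As $g$ is Lipschitz on $[0,T]$ and $g(T)>0$, the quotient $g/P_A$ is then decreasing near $T$. This contradicts $g/P_A<p_*$.\medskip

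\noindent\textbf{Step 2:} We derive a Keller--Osserman condition. Fix an admissible $A_0$ and set $Q(t)=P_{A_0}(t)+Kt$. Suppose that $\int_0^\infty dt/Q=\infty$. Given $B>0$, let $q=2Q+B$, choose $T$ with $\int_0^Tdt/q=s_0$, and set $\Psi(t)=\int_t^Tds/q$. Since $\vartheta\geq\frac12$, the first part of Lemma \ref{L2} applies with $p=g/P_{A_0}$. So $\Psi(u)-d$ has no interior local maximum in $\NN$. This function is negative near $\partial\Omega$ and on $\{d=s_0\}$, hence it is nonpositive in $\NN\cap\Omega$. That is,
\begin{align*}
s_0-d(x)\leq\int_0^{u(x)}\frac{ds}{q(s)}\leq\frac{u(x)}{B}\quad\text{for }x\in\NN\cap\Omega.
\end{align*}
Letting $B\rightarrow\infty$ gives a contradiction. Therefore $\int_0^\infty dt/Q<\infty$. Since $Q$ is increasing, $t/Q(t)\leq2\int_{t/2}^tds/Q\rightarrow0$. It follows that
\begin{align}\label{KO}
\frac{t}{P_{A_0}(t)}\rightarrow0\quad\text{and}\quad\int_0^\infty\frac{dt}{P_{A_0}(t)}<\infty.
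\end{align}

\noindent\textbf{Step 3:} We obtain $P$ by shooting. For $A\geq A_0$ we have $P_A\geq\max\{A,P_{A_0}\}$. By \eqref{KO} we can therefore fix $A$ with $\int_0^\infty dt/P_A<s_0$. For $s\in[0,s_0]$, solve
\begin{align*}
P'=\frac{H(g/P)}{\vartheta(\psi)},\quad \psi'=-\frac1P,\qquad P(0)=A,\quad\psi(0)=s.
\end{align*}
Since $H$ is increasing and $\frac12\leq\vartheta\leq1$, we have $P\geq P_A$ and then $P'\leq2P_A'$. So the solution exists on $[0,\infty)$. By dominated convergence, $\psi(\infty)=s-\int_0^\infty dt/P$ is continuous in $s$. It is negative for $s=0$ and positive for $s=s_0$. A value of $s$ with $\psi(\infty)=0$ gives \eqref{prof}, and $t/P\rightarrow0$ by \eqref{KO}.
\end{proof}

\subsection{$C^0$ bounds near $\partial\Omega$}\label{s23}

Estimates of the following kind, in which $u$ is compared with a one-dimensional profile, are classical for the Laplacian; see e.g.~\cite{BM92,CD10}. Define
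\begin{align*}
E(t)=\int_t^\infty\frac{s}{P(s)^2}\,ds,
\end{align*}
which is finite by Lemma \ref{L3}.

\begin{lem}\label{L4}
There exist constants $C$ and $T$ such that if $u(x)\geq T$, then $x\in\NN$ and
\begin{align*}
|d(x)-\psi(u(x))|\leq CE(u(x)).
\end{align*}
\end{lem}

\begin{proof}
Let $q_+=P+2Kt$ and $\Psi_+(t)=\int_t^\infty ds/q_+\leq\psi(t)$. The function $\Psi_+(u)-d$ tends to zero at $\partial\Omega$ and is nonpositive on $\{d=s_0\}$. Suppose it has a positive maximum at an interior point $x$ of $\NN$, and let $t=u(x)$. Then $d(x)<\psi(t)$, and so
\begin{align*}
\vartheta(d(x))q_+'(t)\geq\vartheta(\psi(t))P'(t)+K=H(g(t)/P(t))+K.
\end{align*}
This contradicts the first part of Lemma \ref{L2} with $p=g(t)/P(t)$. Hence $\Psi_+(u)\leq d$ in $\NN\cap\Omega$.\medskip

Next let $T_1=\max_{\{d=s_0\}}u$ and $q_-=P-2Kt-B$, where $B>0$ is so large that $q_-(T_1)\leq0$. Since $q_-\rightarrow\infty$, it has a largest zero $T_2\geq T_1$. For $t>T_2$ set $\Psi_-(t)=\int_t^\infty ds/q_-\geq\psi(t)$. As $q_-$ is $C^1$, we have $\Psi_-(t)\rightarrow\infty$ as $t\downarrow T_2$. Consider $\Psi_-(u)-d$ on $\NN\cap\Omega\cap\{u>T_2\}$, a set which does not meet $\{d=s_0\}$. This function tends to zero at $\partial\Omega$ and to $+\infty$ at $\{u=T_2\}$. Suppose it has a negative minimum at $x$, and let $t=u(x)$. Then $d(x)>\psi(t)$, and so
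\begin{align*}
\vartheta(d(x))q_-'(t)\leq\vartheta(\psi(t))P'(t)-K=H(g(t)/P(t))-K.
\end{align*}
This contradicts the second part of Lemma \ref{L2} with $p=g(t)/P(t)$. Hence $d\leq\Psi_-(u)$ on this set.\medskip

Finally, $u$ is bounded on $\Omega\setminus\NN$, and $|1/q_\pm-1/P|\leq Ct/P^2$ for large $t$ because $t/P\rightarrow0$. The lemma follows.
\end{proof}

\subsection{A gradient estimate at a point}\label{s24}

We need the following property of cones, which is proved in Appendix \ref{app}. It is a form of the partial uniform ellipticity studied by Yuan \cite{Y22}.

\begin{lem}\label{L5}
Let $\Gamma$ satisfy \eqref{A1}. There exists $c>0$ such that if $(\lambda',-s)\in\Gamma$ with $\lambda'\in\R^{n-1}$ and $s>0$, then $(\lambda',0)-cs(1,\dots,1)\in\Gamma$.
\end{lem}

The next lemma is the key step. It assumes no pointwise bound on the right hand side of the equation. It only assumes a bound on averages centred at the level $U(0)$.

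\begin{lem}\label{L6}
Let $F$ satisfy either \eqref{A1}--\eqref{A3} or \eqref{B1}--\eqref{B2}. For each $\eta\in(0,\frac1{10}]$ there exists $\ep\in(0,1)$ with the following property. Let $|e|=1$, and let $b\geq0$ be continuous on $[-2,2]$ with
\begin{align}\label{avg}
\int_{-r}^rb(s)\,ds\leq\ep r\quad\text{for }0<r\leq2.
\end{align}
Suppose that $U\in C^2(\overline B_1)$ satisfies $U(0)=0$ and, in $\overline B_1$,
\begin{align}\label{hyp}
|U(x)-e\cdot x|\leq\ep,\qquad\nabla^2U\in\Gamma,\qquad0\leq F(\nabla^2U)\leq F\big(\ep I+b(U)\,e\otimes e\big).
\end{align}
Then $|\nabla U(0)-e|\leq\eta$.
\end{lem}

\begin{proof}
Set $A=4$ under \eqref{A1}--\eqref{A3}, and $A=4\Lambda^2$ under \eqref{B1}--\eqref{B2}. Let $\beta=\eta/8$. We first choose $\delta\in(0,\beta/4]$ small depending on $\beta$ and $F$, and then choose $\ep$ small depending on $\delta$, $\beta$ and $F$.\medskip

Define $\phi\in C^2([-2,2])$ by $\phi(0)=0$ and $\phi'(s)=\exp(-A\int_0^sb)$. Then $\phi$ is concave, and \eqref{avg} gives
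\begin{align}\label{phi}
\tfrac34\leq\phi'\leq\tfrac43,\qquad0\leq s-\phi(s)\leq A\ep s^2.
\end{align}
Let $V=\phi(U)$, so that
\begin{align}\label{VU}
\nabla^2U=\frac{\nabla^2V}{\phi'(U)}+A\,b(U)\,\nabla U\otimes\nabla U.
\end{align}
Let $\omega(s)=s-\frac13s^{3/2}$. On $(0,2]$ we have $0<\omega(s)\leq s$, $0<\omega'\leq1$ and $\eta\omega''\leq-\beta$. On $\overline B_1\times\overline B_1$ consider
\begin{align*}
\Phi(x,y)=U(x)-V(y)-e\cdot(x-y)-\eta\,\omega(|x-y|)-\delta(|x|^2+|y|^2).
\end{align*}
It suffices to show that $\Phi\leq0$. Indeed, $\Phi(x,0)\leq0$ gives $U(x)\leq e\cdot x+\eta|x|+\delta|x|^2$, and hence $|\nabla U(0)-e|\leq\eta$.\medskip

Suppose instead that $m:=\max\Phi>0$, and let the maximum be attained at $(x,y)$. By \eqref{hyp} and \eqref{phi},
\begin{align*}
m+\delta(|x|^2+|y|^2)\leq(2+4A)\ep.
\end{align*}
For small $\ep$ we therefore have $m<1$, and $x$ and $y$ are interior points.\medskip

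\noindent\textbf{Step 1:} We show that $x\neq y$. The inequalities $\Phi(x,0)\leq m$ and $\Phi(0,x)\leq m$, together with $V\leq U$, give
\begin{align*}
-m-2|x|\leq V(x)\leq U(x)\leq m+2|x|.
\end{align*}
If $x=y$, then by \eqref{phi},
\begin{align*}
m\leq A\ep U(x)^2-2\delta|x|^2\leq2A\ep m^2+(8A\ep-2\delta)|x|^2<m
\end{align*}
for small $\ep$, a contradiction.\medskip

\noindent\textbf{Step 2:} We record the conditions at the maximum. Let
\begin{align*}
h=\frac{x-y}{|x-y|},\quad R=I-2h\otimes h,\quad X=\nabla^2U(x),\quad Y=\nabla^2V(y),\quad\xi=\nabla U(y).
\end{align*}
From now on $b$ and $\phi'$ are evaluated at $U(y)$. The first order condition in $y$ is $\phi'\xi=e+\eta\omega'h-2\delta y$, and so $|\xi|\geq\frac12$. Let $\zeta,\zeta'\in\R^n$ be such that $\zeta-\zeta'$ is parallel to $h$. Then $|x-y+s(\zeta-\zeta')|$ is affine in $s$ near $0$. Differentiating $\Phi(x+s\zeta,y+s\zeta')$ twice at $s=0$, we obtain
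\begin{align}\label{second}
X\zeta\cdot\zeta-Y\zeta'\cdot\zeta'\leq-\beta|\zeta-\zeta'|^2+2\delta(|\zeta|^2+|\zeta'|^2).
\end{align}

\noindent\textbf{Step 3:} Suppose that $F$ satisfies \eqref{B1}--\eqref{B2}. Taking $\zeta'=R\zeta$ in \eqref{second} gives $RYR\geq X+4\beta\,h\otimes h-4\delta I$. Since $F(X)\geq0$, for small $\delta$ we have
\begin{align*}
F(Y)=F(RYR)\geq4\beta\Lambda^{-1}-4n\Lambda\delta\geq2\beta\Lambda^{-1}.
\end{align*}
By \eqref{VU} and the choice of $A$, it follows that $F(\nabla^2U(y))\geq\beta\Lambda^{-1}+\Lambda b$. On the other hand, \eqref{hyp} gives $F(\nabla^2U(y))\leq\Lambda(n\ep+b)$. This is a contradiction for small $\ep$.\medskip

\noindent\textbf{Step 4:} Suppose that $F$ satisfies \eqref{A1}--\eqref{A3}. We write matrices in block form with respect to $\R^n=h^\perp\oplus\R h$, and let $X'$ be the $h^\perp$ block of $X$. Taking $\zeta=h$ and $\zeta'=0$ in \eqref{second} gives $Xh\cdot h\leq-\beta/2$. By convexity of $\Gamma$,
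\begin{align*}
\operatorname{diag}(X',Xh\cdot h)=\tfrac12(X+RXR)\in\Gamma.
\end{align*}
Lemma \ref{L5} then shows that $\operatorname{diag}(X',0)-\frac{c\beta}2I\in\Gamma$. Next, let $\zeta'$ be arbitrary and let $\zeta$ be its projection onto $h^\perp$. Then \eqref{second} gives $Y\geq\operatorname{diag}(X',0)-4\delta I$. Therefore $Y-\frac{c\beta}4I\in\Gamma$ if $\delta\leq c\beta/16$. By \eqref{VU},
\begin{align*}
\nabla^2U(y)=Z+\theta I+4b\,\xi\otimes\xi,\quad\text{where }Z\in\Gamma\text{ and }\theta=\frac{c\beta}{4\phi'}\geq\frac{c\beta}8.
\end{align*}
If $\ep<c\beta/8$, then \eqref{super} and $4|\xi|^2\geq1$ give
\begin{align*}
F(\nabla^2U(y))\geq F(\theta I+4b\,\xi\otimes\xi)>F(\ep I+b\,e\otimes e),
\end{align*}
which contradicts \eqref{hyp}. This completes the proof.
\end{proof}

\subsection{Choice of levels}\label{s25}

\begin{proof}[Proof of Proposition \ref{P}]
Fix $\eta\in(0,\frac1{10}]$ and let $\ep$ be given by Lemma \ref{L6}. Fix $\gamma\in(0,\frac14]$ with $2\gamma\leq\ep$ and $8\gamma\leq\ep\min_{\NN}|\nabla d|^2$. We will find arbitrarily large $t$ such that $\nabla u\neq0$ and
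\begin{align}\label{goal}
\bigg|\frac{\nabla u}{|\nabla u|}+\frac{\nabla d}{|\nabla d|}\bigg|\leq2\eta\quad\text{on }\{u=t\}.
\end{align}
The sets $\{u=t\}$ approach $\partial\Omega$ uniformly as $t\rightarrow\infty$, and $-\nabla d/|\nabla d|$ is continuous on $\NN$ and equal to $\nu$ on $\partial\Omega$. So the proposition follows from \eqref{goal} on letting $\eta\rightarrow0$.\medskip

\noindent\textbf{Step 1:} We find intervals on which $P$ is almost constant, and whose thickness in space is much larger than the error in Lemma \ref{L4}. Choose $0=a_0<a_1<\dots$ with $P(a_i)=(1+\gamma)^iP(0)$. Then $a_i\rightarrow\infty$. Set
\begin{align*}
w_i=\frac{a_{i+1}-a_i}{P(a_i)},\qquad v_i=\frac{a_{i+1}}{P(a_i)}=\sum_{l=0}^i(1+\gamma)^{l-i}w_l.
\end{align*}
We have $\sum_iw_i\leq(1+\gamma)\psi(0)<\infty$, and therefore also $\sum_iv_i<\infty$. As $w_i>0$ and $w_i\rightarrow0$, there is an infinite set $J$ of indices $j$ such that $w_i\leq w_j$ for all $i\geq j$. For $j\in J$,
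\begin{align}\label{Ew}
E(a_j)\leq\sum_{i\geq j}w_iv_i\leq w_j\sum_{i\geq j}v_i=o(w_j).
\end{align}
Here and below, $o(\cdot)$ refers to the limit $j\rightarrow\infty$ in $J$, and it is uniform in all other variables.\medskip

\noindent\textbf{Step 2:} We choose the level. Let $j\in J$ be large, and write
\begin{align*}
I_j=[a_j,a_{j+1}],\qquad m=P(a_j),\qquad\tau=\frac{|I_j|}6=\frac{mw_j}6.
\end{align*}
The function $P'\chi_{I_j}$ is nonnegative and has integral $\gamma m$. By the Hardy--Littlewood weak type inequality, its centred maximal function exceeds $2\gamma m/\tau$ on a set of measure at most $\frac32\tau$. The middle third of $I_j$ has length $2\tau$, so it contains a point $t$ such that
\begin{align}\label{max}
\int_{t-r\tau}^{t+r\tau}P'(s)\,ds\leq4\gamma mr\quad\text{for }0<r\leq2.
\end{align}

\noindent\textbf{Step 3:} We show that $u$ is flat near each point $x$ with $u(x)=t$. Define
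\begin{align*}
e=-\frac{\nabla d(x)}{|\nabla d(x)|},\qquad\rho=\frac{\tau}{m|\nabla d(x)|}=\frac{w_j}{6|\nabla d(x)|},\qquad U(z)=\frac{u(x+\rho z)-t}{\tau}.
\end{align*}
Let $r\in(0,1]$ be such that $B_{r\rho}(x)\subset\Omega$ and $u\in I_j$ on $B_{r\rho}(x)$. This holds for small $r$. By Lemma \ref{L4}, \eqref{Ew} and Taylor's theorem, for $|z|<r$ we have
\begin{align*}
\psi(t)-\psi(u(x+\rho z))=d(x)-d(x+\rho z)+o(w_j)=\frac\tau m\big(e\cdot z+o(1)\big).
\end{align*}
By the mean value theorem, the left hand side equals $\tau U(z)/m'$ for some $m'\in[m,(1+\gamma)m]$. Hence, for large $j$,
\begin{align}\label{flat}
|U(z)-e\cdot z|\leq\gamma+o(1)\leq2\gamma.
\end{align}
In particular $|u-t|\leq\frac32\tau$ on $B_{r\rho}(x)$. So the closure of this ball lies in $\Omega$, and on it $u$ takes values in the interior of $I_j$. By continuity in $r$, we conclude that $U\in C^2(\overline B_1)$ and that \eqref{flat} holds on $\overline B_1$.\medskip

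\noindent\textbf{Step 4:} We apply Lemma \ref{L6}. On $I_j$ we have $P\leq2m$, and $H(g/P)\leq P'$ by \eqref{prof}. The third property in Lemma \ref{L1}, with $p=g/P$, therefore gives
\begin{align*}
0\leq g\leq2m\,F(I+P'\,e\otimes e)\quad\text{on }I_j.
\end{align*}
Since $F(\nabla^2U)=\rho^2\tau^{-1}g(t+\tau U)$, it follows that
\begin{align*}
0\leq F(\nabla^2U)\leq F\big(\theta I+b(U)\,e\otimes e\big),\quad\text{where }\theta=\frac{2m\rho^2}{\tau},\quad b(s)=\theta P'(t+\tau s).
\end{align*}
Here $\theta=2\rho/|\nabla d(x)|\leq\ep$ for large $j$. Moreover, by \eqref{max},
\begin{align*}
\int_{-r}^rb(s)\,ds\leq\frac\theta\tau\cdot4\gamma mr=\frac{8\gamma r}{|\nabla d(x)|^2}\leq\ep r\quad\text{for }0<r\leq2.
\end{align*}
Together with \eqref{flat}, this verifies the hypotheses of Lemma \ref{L6}, and so $|\nabla U(0)-e|\leq\eta$. As $\nabla u(x)$ is a positive multiple of $\nabla U(0)$, we obtain \eqref{goal}.
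\end{proof}

\section{Moving planes and proofs of Theorems \ref{TA}, \ref{TB} and \ref{TC}}\label{s3}

With Proposition \ref{P} in hand, we can move planes in the sublevel sets $\Omega_j=\{u<t_j\}$. These sets are not known to be symmetric, but they are relatively compact in $\Omega$. For $\alpha\in\R$, write $x^\alpha=(2\alpha-x_1,x')$. All three theorems will follow from:

\begin{prop}\label{Q}
Let $u$ solve \eqref{eq} in one of the settings (S1)--(S3). Suppose that $\Omega$ is symmetric about $\{x_1=0\}$ and satisfies \eqref{dom}. Then for each $\alpha>0$,
\begin{align*}
u(x)>u(x^\alpha)\text{ in }\Omega\cap\{x_1>\alpha\}\quad\text{and}\quad\partial_1u>0\text{ on }\Omega\cap\{x_1=\alpha\}.
\end{align*}
\end{prop}

\subsection{Reflection of the sublevel sets}

\begin{lem}\label{L7}
Assume the hypotheses of Proposition \ref{Q} and fix $\alpha_0>0$. For all large $j$, the following holds: if $u(x)\leq t_j$ and $x_1>\alpha\geq\alpha_0$, then $x^\alpha\in\Omega_j$.
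\end{lem}

\begin{proof}
By \eqref{dom}, the set
\begin{align*}
\mathcal K=\{(s,x'):(x_1,x')\in\overline\Omega,\ |s|\leq x_1-\alpha_0/2\}
\end{align*}
is a compact subset of $\Omega$. So $u<t_j$ on $\mathcal K$ for large $j$. By \eqref{dom} and Proposition \ref{P}, for large $j$ we also have
\begin{align}\label{trans}
\partial_1u>0\quad\text{on }\{u=t_j\}\cap\{x_1\geq\alpha_0/2\}.
\end{align}
Let $s=2\alpha-x_1$. If $s<\alpha_0/2$, then $|s|\leq x_1-\alpha_0/2$, and so $x^\alpha\in\mathcal K\subset\Omega_j$. If $s\geq\alpha_0/2$, consider $u$ on the segment from $x^\alpha$ to $x$, which lies in $\Omega$. By \eqref{trans}, if $u\geq t_j$ at some point of this segment, then $u>t_j$ at all later points. Since $u(x)\leq t_j$, we must have $u(x^\alpha)<t_j$.
\end{proof}

\subsection{Symmetry via moving planes}

We follow Berestycki \& Nirenberg \cite{BN91}, and use their maximum principle in sets of small measure \cite[Proposition 1.1]{BN91}. Let $L=a^{il}\partial_{il}+c$ be uniformly elliptic with bounded coefficients. Then there is $v_0>0$, depending only on $n$, these bounds and $\operatorname{diam}\Omega$, such that the following holds. If $\Sigma\subset\Omega$ is open with $|\Sigma|<v_0$, and $w\in C^2(\Sigma)\cap C^0(\overline\Sigma)$ satisfies $Lw\leq0$ in $\Sigma$ and $w\geq0$ on $\partial\Sigma$, then $w\geq0$ in $\Sigma$.

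\begin{proof}[Proof of Proposition \ref{Q}]
Fix $\alpha_0>0$, and fix $j$ as in Lemma \ref{L7}. For $\alpha\geq\alpha_0$, set
\begin{align*}
\Sigma_\alpha=\Omega_j\cap\{x_1>\alpha\},\qquad w_\alpha(x)=u(x)-u(x^\alpha).
\end{align*}
By Lemma \ref{L7}, the reflection of $\overline\Sigma_\alpha$ lies in $\overline\Omega_j$. Moreover, $w_\alpha=0$ on $\partial\Sigma_\alpha\cap\{x_1=\alpha\}$ and $w_\alpha>0$ on the rest of $\partial\Sigma_\alpha$.\medskip

Both $u$ and its reflection solve the equation in $\Sigma_\alpha$, and $g$ is Lipschitz on $[\min u,t_j]$. Hence $L_\alpha w_\alpha=0$ in $\Sigma_\alpha$ for an operator $L_\alpha$ as above, with bounds independent of $\alpha$. In the setting (S2), the ellipticity of $L_\alpha$ follows from \eqref{B2}. In the other two settings, the matrices $\nabla^2u(x)$ with $x\in\overline\Omega_j$ and their orthogonal conjugates lie in a compact convex subset of $\Gamma$, on which the derivative of $F$ is uniformly positive definite.\medskip

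Let $\alpha_*$ be the infimum of those $\alpha\geq\alpha_0$ such that $w_{\alpha'}\geq0$ in $\Sigma_{\alpha'}$ for all $\alpha'\geq\alpha$. It is finite, because $\Sigma_\alpha$ is empty for large $\alpha$. By continuity, $w_{\alpha_*}\geq0$ in $\Sigma_{\alpha_*}$. Every component of $\Sigma_{\alpha_*}$ has a boundary point with $x_1>\alpha_*$, at which $w_{\alpha_*}>0$. The strong maximum principle therefore gives $w_{\alpha_*}>0$ in $\Sigma_{\alpha_*}$.\medskip

Suppose that $\alpha_*>\alpha_0$. Choose a compact set $S\subset\Sigma_{\alpha_*}$ (possibly empty) with $|\Sigma_{\alpha_*}\setminus S|<v_0/2$. For $\alpha$ slightly smaller than $\alpha_*$, we have $w_\alpha>0$ on $S$ and $|\Sigma_\alpha\setminus S|<v_0$. The maximum principle in $\Sigma_\alpha\setminus S$ then gives $w_\alpha\geq0$ in $\Sigma_\alpha$, which contradicts the definition of $\alpha_*$. So $\alpha_*=\alpha_0$, and $w_{\alpha_0}>0$ in $\Sigma_{\alpha_0}$. By the Hopf lemma, $2\partial_1u=\partial_1w_{\alpha_0}>0$ on $\Omega_j\cap\{x_1=\alpha_0\}$. The sets $\Omega_j$ exhaust $\Omega$ and $\alpha_0>0$ was arbitrary, so the proposition follows.
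\end{proof}

\subsection{Proofs of Theorems \ref{TA}, \ref{TB} and \ref{TC}}

\begin{proof}[Proof of Theorem \ref{TC}]
We are in the setting (S2) or (S3). Letting $\alpha\rightarrow0$ in Proposition \ref{Q} gives $u(x_1,x')\geq u(-x_1,x')$ for $x_1>0$. The function $u(-x_1,x')$ also solves \eqref{eq}, so the reverse inequality holds as well. The sign of $\partial_1u$ is part of Proposition \ref{Q}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{TA} and \ref{TB}]
Rescaling $x$ multiplies $g$ by a positive constant, so we may assume that $\Omega$ is the unit ball. We are then in the setting (S1) or (S2). The problem is invariant under rotations, so the preceding argument applies in every direction. Thus $u$ is symmetric about every hyperplane through the origin, and $\partial_ru>0$ away from the origin.
\end{proof}

\begin{appendices}
\section{Proof of Lemma \ref{L5}}\label{app}

By scaling we may take $s=1$. Write $\lambda=(\lambda',-1)\in\Gamma$. Let $l$ be the largest number of negative entries that a vector in $\Gamma$ can have. Then $1\leq l\leq n-1$, as $\Gamma\subseteq\Gamma_1^+$. Take a vector in $\Gamma$ with $l$ negative entries. By increasing its entries and rescaling, we find $\ep_0\in(0,1]$, depending only on $\Gamma$, such that every vector with $l$ entries equal to $-\ep_0$ and $n-l$ entries equal to $1$ lies in $\Gamma$.\medskip

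Choose a set $S$ of $n-l$ indices $i$ with $\lambda_i\geq0$. For each $i\in S$ in turn, decrease the $i$'th entry by $\frac1n$ and increase the last entry by $\frac1n$. Before each such step the $i$'th entry exceeds the last entry by at least $\frac1n$. So the new vector is a convex combination of the old one and a transposition of it, and it lies in $\Gamma$. At the end, the last entry is at most $-\frac1n$.\medskip

Now add $\frac1{2n}v$, where $v\in\Gamma$ has entries $1$ on $S$ and $-\ep_0$ elsewhere. The result lies in $\Gamma$, and each of its entries is at most the corresponding entry of $(\lambda',0)-\frac{\ep_0}{2n}(1,\dots,1)$. The lemma follows with $c=\ep_0/(2n)$.\qed
\end{appendices}

\end{document}
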